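\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=23mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\tU}{\widetilde U}
\newcommand{\bw}{\mathbf w}
\newcommand{\bU}{\bar{\mathbf U}}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\wpar}{w^{\mathrm p}}
\newcommand{\cs}{\mathsf c}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Stability of Chapman--Jouguet detonations]
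{Stability and logarithmic lag of Chapman--Jouguet detonations for the
reacting compressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a viscous Chapman--Jouguet detonation with a Taylor rarefaction
wave attached to its rear. Both waves may have any strength. Assuming that the
detonation profile has the generic algebraic tail and is spectrally stable, we
prove that the composite wave is asymptotically stable and that the front is
located at
\[
 st-K_{\rm CJ}\log t+X_\infty+O(t^{-1/2+\varepsilon}).
\]
Here $s$ is the Chapman--Jouguet speed, and $K_{\rm CJ}>0$ is explicit and
independent of the data, the kinetics and the strength of the rarefaction. For
the viscous $p$-system near a nondegenerate maximum of the sound speed, the
same result holds, with a shift of the opposite sign, for weak sonic shocks
followed by a rarefaction. In that case we also prove the spectral stability.
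Stability is obtained by joining a weighted relative entropy estimate to a
resolvent estimate at the front. The position is found by applying to the
antiderivative of the perturbation a Cole--Hopf conjugation whose weight
vanishes at the front.
\end{abstract}

\maketitle

\section{Introduction}

We consider a viscous, heat-conducting, reacting gas on the line. In Lagrangian
mass coordinates it is governed by
\begin{equation}\label{eq:rns}
\begin{aligned}
 &v_t-u_x=0,\qquad u_t+p_x=\Big(\frac{\mu u_x}{v}\Big)_x,\qquad
 z_t=\Big(\frac{\delta z_x}{v^2}\Big)_x-\omega(\theta)z,\\
 &\Big(c_v\theta+\frac{u^2}2\Big)_t+(pu)_x
 =\Big(\frac{\kappa\theta_x+\mu uu_x}{v}\Big)_x+Q\,\omega(\theta)z .
\end{aligned}
\end{equation}
The unknowns are the specific volume $v$, the velocity $u$, the temperature
$\theta$ and the fraction $z$ of unburned gas. The pressure is
$p=(\gamma-1)c_v\theta/v$ with $\gamma>1$, the constants
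$\mu,\kappa,\delta,c_v,Q$ are positive, and the rate $\omega\ge0$ is smooth and
vanishes below an ignition temperature. We treat at the same time the viscous
$p$-system
\begin{equation}\label{eq:psys}
 v_t-u_x=0,\qquad u_t+p(v)_x=\Big(\frac{\mu u_x}{v}\Big)_x,
\end{equation}
where $p$ is smooth and $p'<0$, but $p$ need not be convex.

A detonation that is not driven by a piston is expected to travel at the
Chapman--Jouguet (CJ) speed, at which the burned gas leaves the front exactly at
the speed of sound. The gas then expands through a rarefaction fan attached to
the front, the Taylor wave \cite{Taylor}. The same pattern, a sonic shock with
an attached fan, occurs for \eqref{eq:psys} when $p$ has an inflection point.
Sonicity causes two difficulties. The viscous profile approaches the sonic state
only like $1/|x|$, and the front and the fan never separate.

Viscous detonation profiles were constructed by Gardner \cite{Gardner}, Wagner
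\cite{Wagner}, and Gasser and Szmolyan \cite{GS}. Their stability theory was
developed for noncharacteristic fronts. For scalar combustion models, Liu and
Ying \cite{LiuYing} treated strong detonations, and Liu and Yu \cite{LiuYu} and
Szepessy \cite{Szepessy} treated weak ones. Lyng, Raoofi, Texier and Zumbrun
\cite{LRTZ} proved for Majda's model that spectral stability implies nonlinear
stability. For \eqref{eq:rns}, Tan and Tesei \cite{TanTesei} handled strong
detonations with small heat release, and Texier and Zumbrun \cite{TZ} passed
from spectral to nonlinear stability for strong detonations of any amplitude.
The CJ case lies outside these results.

Sonic shocks without a fan were studied by Matsumura and Nishihara \cite{MN} for
scalar laws, by Matsumura and Mei \cite{MM} for zero-mass perturbations in
viscoelasticity, and by Howard \cite{Howard} for parabolic systems of two
equations under a spectral condition. Huang, Wang and Zhang \cite{HWZ} proved
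the stability of a sonic shock with an attached fan for the scalar law with
cubic flux. Logarithmic shifts of scalar sonic fronts were found by Henkin,
Shananin and Tumanov; see \cite{HST} and its references. For gas dynamics,
composite waves containing a shock were treated by Kang, Vasseur and Wang
\cite{KVW}, with decay rates by Chen \cite{Chen}, and with large perturbations
by Zhang and Zhao \cite{ZZ}. There the shock is noncharacteristic and moves away
from the other waves.

This leaves open whether a CJ detonation with its Taylor wave is nonlinearly
stable, and where its front is at large times. To our knowledge, neither
question has been answered for a sonic front with an attached fan in any viscous
system. Theorem~\ref{thm:main} answers both for spectrally stable profiles with
the generic tail. The front of \eqref{eq:rns} falls behind $st$ by
$K_{\rm CJ}\log t$, where
\begin{equation}\label{eq:KCJ}
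 K_{\rm CJ}=\frac{6v_m}{(\gamma+1)\,s\,\Delta\,(2v_m-(\gamma-1)\Delta)}
 \Big(\mu+\frac{(\gamma-1)\kappa}{\gamma c_v}\Big),
 \qquad \Delta=v_+-v_m ,
\end{equation}
and $v_+$, $v_m$ are the specific volumes ahead of and just behind the front.
Theorem~\ref{thm:psys} removes the spectral assumption for a class of weak sonic
shocks of \eqref{eq:psys}.

We locate the front with an idea of Li, Wang, Song and Xu \cite{LWSX}, who used
it for small perturbations of a constant state. They pass to the antiderivative
of the remainder and multiply it by the Cole--Hopf weight of the underlying
Burgers wave. This removes a critical first-order term, and a Gaussian mode can
then be extracted. In our problem the tail and the fan add up, in the sonic
family, to an exact Burgers solution of infinite mass:
\begin{equation}\label{eq:dipole}
 \Theta=-\frac{2d}{x}+\frac x\tau=-2d\,\frac{\phi_x}{\phi},\qquad
 \phi(x,\tau)=|x|\,\tau^{-3/2}e^{-x^2/(4d\tau)},\qquad x<0 .
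\end{equation}
Here $x$ is measured from the front, $\tau$ is a shifted time, and $d$ is the
sound diffusivity. The weight $\phi$ is the dipole solution of the heat
equation. In contrast with \cite{LWSX} it has a zero, so the conjugation leads
to a Dirichlet problem on a half-line. The coefficient of the dipole mode
converges, and it determines the position of the front. The Dirichlet decay
$\tau^{-3/2}$ is also the source of Bramson's correction for pulled fronts
\cite{Bramson,HNRR,AS}.

Before this can be used, the perturbation must be shown to decay. The useful
fact is that $\Theta_x=2d/x^2+1/\tau$ is positive: the tail is expansive, as the
fan is. Moreover, all other characteristics cross the front from right to left.
The relative entropy \cite{Dafermos}, with a monotone weight in the manner of
\cite{Goodman,KVW}, therefore dissipates outside a bounded interval. On that
interval we use the spectral assumption. The two estimates are joined by taking
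slightly different powers of $|x|$ in their weights. A similar division into an
exterior multiplier estimate and an interior spectral estimate is used for local
energy decay of waves \cite{MST}. No pointwise Green function bounds are needed.

Section~\ref{sec:main} states the results. Section~\ref{sec:exact} derives the
perturbation equations and performs the conjugation. Section~\ref{sec:linear}
contains the weighted entropy inequality and the linear estimate.
Section~\ref{sec:decay} proves decay near the front and extracts the dipole
mode. Section~\ref{sec:energy} closes the argument with a uniform energy
estimate. Theorem~\ref{thm:psys} is proved in Appendix~\ref{app}.

\section{Main results}\label{sec:main}

Put $U=(v,u,c_v\theta+u^2/2)$. In a frame moving with speed $s>0$, system
\eqref{eq:rns} reads
\begin{equation}\label{eq:sys}
 U_t+F(U)_x=(B(U)U_x)_x+\bQ\,\omega(U)z,\qquad
 z_t-sz_x=(\nu(U)z_x)_x-\omega(U)z,
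\end{equation}
where $F(U)=(-u,p,pu)-sU$, $\bQ=(0,0,Q)$ and $\nu=\delta/v^2$. System
\eqref{eq:psys} has the same form with $U=(v,u)$. For it, everything below that
refers to the reactant is to be omitted.

We write vectors as $w=(w_1,\wpar)$, where $\wpar$ collects the parabolic
components. The component $F_1$ is linear. The first row and column of $B$
vanish, and the remaining block is lower triangular with positive diagonal. Let
$\eta=-c_v\log(\theta v^{\gamma-1})$ for \eqref{eq:rns} and
$\eta=u^2/2-\int p\,dv$ for \eqref{eq:psys}, and put $H=\nabla^2\eta$ and
$A=F'$. Then $H$ is positive definite and block diagonal, the matrices $HA$ and
$HB$ are symmetric, and $w\cdot HBw\ge c|\wpar|^2$.

The largest eigenvalue of $A(U)$ is simple and equals $\lambda(U)=\cs(U)-s$,
where $\cs^2=\gamma p/v$ or $\cs^2=-p'(v)$. Where this field is genuinely
nonlinear, we normalize its eigenvectors by $\nabla\lambda\cdot r(U)=1$ and
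$l(U)\cdot r(U)=1$. We assume the following.

\begin{itemize}
\item[(H1)] System \eqref{eq:sys} has a stationary heteroclinic profile
$\bU=(\bar U,\bar z)$ with limits $(U_m,0)$ at $-\infty$ and $(U_+,1)$ at
$+\infty$, where
\[
 \lambda(U_m)=0>\lambda(U_+).
\]
The convergence at $-\infty$ is not exponential. For \eqref{eq:rns},
$v_+>v_m$ and $\omega$ vanishes near $U_+$.
\item[(H2)] For some $q_-<0$, the field is genuinely nonlinear and $\omega>0$
along the rarefaction curve $U^R(q)$, $q_-\le q\le0$, defined by
$dU^R/dq=r(U^R)$ and $U^R(0)=U_m$.
\item[(S)] Let $\cL$ be the linearization of \eqref{eq:sys} at $\bU$. If
$\cL\bw=\Lambda\bw$ with $\bw\in H^2(\R)$ and $\re\Lambda\ge0$, then $\bw$ is a
multiple of $\bU_x$.
\end{itemize}

The sonic state is a saddle-node of the profile equation. The condition on the
tail in (H1) only excludes orbits in its strong unstable manifold. Note that
$\lambda(U^R(q))=q$. From now on $r$ and $l$ without argument are taken at
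$U_m$, and
\[
 d=l\cdot B(U_m)r>0,\qquad J=U_++\bQ-U_m .
\]
Lemma~\ref{lem:constants} shows that $l\cdot J\ne0$.

Fix a smooth convex function $P$ with $P(x)=\max(x,0)$ for $|x|\ge1$. For large
$\tau$ define
\begin{equation}\label{eq:background}
 q(x,\tau)=q_-+\frac{P(x-q_-\tau)-P(x)}{\tau},\qquad
 \tU(x,\tau)=\bar U(x)+U^R(q(x,\tau))-U_m .
\end{equation}
Thus $U^R(q)$ is the centered fan with its two corners rounded.

\begin{theorem}\label{thm:main}
Assume {\rm(H1)}, {\rm(H2)} and {\rm(S)}. There are $k>0$ and
$\sigma_0\in(0,1/10]$ such that, for every $\sigma\in(0,\sigma_0]$, the
following holds for all sufficiently large $T$. Suppose that the data for
\eqref{eq:sys} are $(\tU(\cdot,T)+w_0,\bar z+y_0)$ with
\begin{equation}\label{eq:data}
 \|(w_0,y_0)\|_{H^1}^2+\int_0^\infty e^{kx}|w_0|^2\,dx
 +\int_\R e^{k|x|}y_0^2\,dx\le T^{-1}.
\end{equation}
Then the solution is global. Put $\tau=T+t$. There is $X\in C^1([0,\infty))$
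such that the perturbation $\bw=(w,y)$ defined by
\begin{equation}\label{eq:pert-def}
 (U,z)(x+X(t),t)=(\tU(x,\tau),\bar z(x))+\bw(x,t)
\end{equation}
satisfies
\begin{equation}\label{eq:main-decay}
 \|\bw(t)\|_{H^1}\le T^{-1/8},\qquad
 \lim_{t\to\infty}\|\bw(t)\|_{L^\infty}=0,\qquad
 \int_{-\tau^{7/8}}^\infty|\bw(x,t)|^2\,dx\le C\tau^{-1+3\sigma}.
\end{equation}
Moreover, there is $X_\infty\in\R$ such that, as $t\to\infty$,
\begin{equation}\label{eq:main-shift}
 X(t)=\frac{3d}{l\cdot J}\log t+X_\infty+O(t^{-1/2+4\sigma}).
\end{equation}
For \eqref{eq:rns} one has $3d/(l\cdot J)=-K_{\rm CJ}<0$.
\end{theorem}

\begin{theorem}\label{thm:psys}
Consider \eqref{eq:psys} with $p''(v_*)=0<p'''(v_*)$. Let $v_m\ne v_*$ be
sufficiently close to $v_*$, let $u_m\in\R$, and put $s=\cs(v_m)$. Then there is
a profile satisfying {\rm(H1)} and {\rm(S)}. Hence the conclusions of
Theorem~\ref{thm:main} hold for every fan satisfying {\rm(H2)}, with
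\[
 \frac{3d}{l\cdot J}=\frac{3\mu}{2v_m\,\cs'(v_m)\,(v_+-v_m)}>0 .
\]
\end{theorem}

\begin{remark}
Taking $T$ large means that the initial fan is wide. It puts no restriction on
the amplitudes. The class \eqref{eq:data} contains data that are constant on
each side of a bounded interval, since cutting off the tail at $x=-MT$ costs
$O(1/(MT))$.
\end{remark}

\begin{remark}
We do not verify (S) for \eqref{eq:rns}. Some spectral assumption is to be
expected, because detonations can lose stability through galloping; see
\cite{TZ}. Profiles with an exponential sonic tail, and patterns in which the
fan runs ahead of the front, are not treated here.
\end{remark}

Constants $c,C>0$ may depend on the wave and on $\sigma$, but not on $T$ or $t$.
Constants $c_0,C_0$ are also independent of $\sigma$. Integrals without limits
are over $x\in\R$. We write $\|\cdot\|=\|\cdot\|_{L^2}$ and
\[
 w_\perp=w-(l\cdot w)r,\qquad \varrho(x)=\frac1{1+\max(-x,0)},\qquad
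 n(x,\tau)=\frac{\log(2+|x|)}{|x|}+\frac{|x|}\tau .
\]
Note that $n^2\ge c/\tau$.

\section{Exact equations for the perturbation}\label{sec:exact}

\subsection{The profile and its sonic tail}

The quantity $U+\bQ z$ is conserved by \eqref{eq:sys}, with flux
\[
 \cF(U,z)=F(U)-B(U)U_x-\bQ\,(sz+\nu(U)z_x).
\]
In particular $\cF(\bar U,\bar z)$ is constant. We shall also use that, at any
constant state,
\begin{equation}\label{eq:dissip}
 \det(\Lambda+i\xi A+\xi^2B)\ne0\qquad
 \text{for }\xi\in\R,\quad\re\Lambda\ge0,\quad(\Lambda,\xi)\ne(0,0).
\end{equation}
Indeed, let $w$ be a null vector and $\xi\ne0$. Pairing with $Hw$ gives
$\wpar=0$, and the second row then gives $p_vw_1=0$.

\begin{lemma}\label{lem:profile}
As $x\to-\infty$,
\begin{equation}\label{eq:tail}
 \bar U-U_m=-\frac{2d}{x}r+O\Big(\frac{\log|x|}{x^2}\Big),\qquad
 \bar U_x=\frac{2d}{x^2}r+O\Big(\frac{\log|x|}{|x|^3}\Big),\qquad
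 \bar U_{xx}=O(|x|^{-3}).
\end{equation}
For small $k>0$, the function $\bar z$ on $x<0$ and the function $\bU-(U_+,1)$
on $x>0$ are $O(e^{-4k|x|})$, together with their derivatives.
\end{lemma}

\begin{proof}
The first component of $\cF={\rm const}$ expresses $v$ through $u$. The other
components and the reactant equation form an autonomous ODE for
$(U^{\rm p},z,z_x)$, which we call the profile ODE. Its linearization at the
burned state is block triangular. The eigenvalues $\varsigma$ solve
$\nu\varsigma^2+s\varsigma-\omega=0$ or $\det(A-\varsigma B)=0$. By
\eqref{eq:dissip} the only one on the imaginary axis is $0$, and it is simple
because $l\cdot Br\ne0$.

There is therefore a one-dimensional center manifold, which can be taken in the
invariant set $z=z_x=0$. Parametrize it by $j=l\cdot(U-U_m)$. Since
$l\cdot F''[r,r]=1$, the relation $l\cdot\cF={\rm const}$ gives
$j_x=j^2/(2d)+O(j^3)$. As $x\to-\infty$, the profile approaches an orbit on this
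manifold exponentially fast, and by (H1) that orbit is not the equilibrium.
Hence $1/j=-x/(2d)+O(\log|x|)$, which gives \eqref{eq:tail} and the decay of
$\bar z$.

For large positive $x$ we have $\omega(\bar U)=0$, so
$\nu\bar z_x=-s(\bar z-1)$. The equation for $\bar U$ is then autonomous, and
$U_+$ is a hyperbolic equilibrium by \eqref{eq:dissip} and $\det A(U_+)\ne0$.
\end{proof}

\begin{lemma}\label{lem:constants}
For \eqref{eq:rns}, $l\cdot J<0$ and $3d/(l\cdot J)=-K_{\rm CJ}$. For
\eqref{eq:psys}, $d=\mu/(2v_m)$ and $l\cdot J=\cs'(v_m)(v_+-v_m)\ne0$.
\end{lemma}

\begin{proof}
As a linear form, $l=-(Dp+s\,Du)/(2s^2r_1)$, where $D$ is the differential at
$U_m$. The Rankine--Hugoniot relations give $J_1=\Delta$, $J_2=-s\Delta$ and
$p_+=p_m-s^2\Delta$. For \eqref{eq:psys} we have $r=(1,-s)/\cs'(v_m)$, and the
claim follows. For \eqref{eq:rns} we have in addition $J_3-u_mJ_2=-p_+\Delta$,
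$s^2=\gamma p_m/v_m$ and $r_1=-2v_m/((\gamma+1)s)$. Substitution gives
\[
 l\cdot J=-\frac{(\gamma+1)s\Delta}{4v_m^2}\big(2v_m-(\gamma-1)\Delta\big),
 \qquad d=\frac1{2v_m}\Big(\mu+\frac{(\gamma-1)\kappa}{\gamma c_v}\Big).
\]
Finally $0<\Delta<p_m/s^2=v_m/\gamma$, because $p_+>0$.
\end{proof}

\subsection{The background and its residual}

By \eqref{eq:background}, $q=0$ for $x\ge1$, $q=x/\tau$ for
$q_-\tau+1\le x\le-1$, and $q=q_-$ for $x\le q_-\tau-1$. We call the two
remaining intervals the corners. Everywhere $0\le q_x\le1/\tau$ and
$|q|\le(1+|x|)/\tau$. The functions $q_{xx}$ and $q_t+qq_x$ are supported in the
corners, where
\begin{equation}\label{eq:q}
 |q_{xx}|\le C\tau^{-1},\qquad
 |q_t+qq_x|+|(q_t+qq_x)_x|\le C\tau^{-2}.
\end{equation}
Write $U^R$ for $U^R(q(x,\tau))$, and define
\begin{align*}
 \cS&=\tU_t+F(\tU)_x,\qquad
 \cR=\cS-(B(\tU)\tU_x)_x-\bQ\,\omega(\tU)\bar z,\\
 \cR^z&=-s\bar z_x-(\nu(\tU)\bar z_x)_x+\omega(\tU)\bar z,\qquad
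 G=l\cdot\Big(\cF(\tU,\bar z)-\cF(\bar U,\bar z)-\int_x^\infty U^R_t\,dx'\Big).
\end{align*}

\begin{lemma}\label{lem:residual}
For $x\ge1$ we have $\cR=0$, $\cR^z=0$ and $\cS=O(e^{-4kx})$. For $x\le1$,
\begin{gather}
 |\cR|\le C\Big(\frac{\varrho^2\log(2+|x|)}{\tau}+\frac1{(\tau+|x|)^2}
 +\frac{\mathbf 1_{\{|x-q_-\tau|\le1\}}}{\tau}\Big),\qquad
 |\cR^z|\le\frac{Ce^{-3k|x|}}{\tau},\label{eq:res}\\
 |\cS|\le C(\varrho^3+\varrho\tau^{-1}+\tau^{-2}).\label{eq:S}
\end{gather}
Moreover $\|\cR\|_{L^1}+\|\cR\|+\|\partial_x\cR_1\|\le C\tau^{-1}$, and
\begin{equation}\label{eq:G}
 G=-\frac{3d}\tau+O\Big(\frac n\tau\Big)\qquad\text{for }x<0 .
\end{equation}
\end{lemma}

\begin{proof}
For $x\ge1$ we have $\tU=\bar U$. For $x\le1$, put $V=\bar U-U_m$ and
$U^R-U_m=q\,\hat r(q)$, so that $\hat r(0)=r$. Let
\[
 \Sigma=F(\tU)-F(\bar U)-F(U^R)+F(U_m),\qquad
 \Sigma^B=(B(\tU)-B(\bar U))\bar U_x+B(\tU)r(U^R)q_x .
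\]
Then $\cS=F(\bar U)_x+r(U^R)(q_t+qq_x)+\Sigma_x$, and
\begin{align*}
 \cR&=r(U^R)(q_t+qq_x)+(\Sigma-\Sigma^B)_x
 -\bQ(\omega(\tU)-\omega(\bar U))\bar z,\\
 G&=l\cdot(\Sigma-\Sigma^B)+O(\tau^{-1}e^{-3k|x|}+\tau^{-2}).
\end{align*}
We have $\Sigma=M[V,q\hat r(q)]$, where the bilinear map $M$ depends smoothly on
$(V,q)$ and equals $F''(U_m)$ at the origin. Between the corners,
$\Sigma=\tau^{-1}M[xV,\hat r(q)]$. By \eqref{eq:tail}, $xV=-2dr+O(n)$ and
$(xV)_x=O(\varrho^2\log(2+|x|))$. Hence in this region
\[
 l\cdot\Sigma=-\frac{2d}\tau+O\Big(\frac n\tau\Big),\qquad
 l\cdot\Sigma^B=\frac d\tau+O\Big(\frac n\tau\Big),\qquad
 |\Sigma_x|+|\Sigma^B_x|\le\frac{C\varrho^2\log(2+|x|)}\tau+\frac C{\tau^2}.
\]
For $|x|\le1$, the functions $\Sigma$, $\Sigma^B$ and their derivatives are
$O(\tau^{-1})$. For $x\le q_-\tau+1$ we have $n\ge c$,
$|\Sigma|+|\Sigma^B|\le C\tau^{-1}$, $|\Sigma_x|\le Cx^{-2}$ and
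$|\Sigma^B_x|\le C(x^{-2}+|q_{xx}|)$.

The profile equation gives $F(\bar U)_x=O(\varrho^3)$. Together with
$|\tU-\bar U|\le C(1+|x|)/\tau$, it also gives the bound on $\cR^z$. Finally
$\cR_1=r_1(U^R)(q_t+qq_x)$, because $F_1$ is linear and the first row of $B$
vanishes.
\end{proof}

\subsection{The perturbation and its antiderivative}

From now on $(U,z)=(\tU+w,\bar z+y)$ denotes the shifted solution
\eqref{eq:pert-def}. Put $g=\omega(U)z-\omega(\tU)\bar z$. Then
\begin{equation}\label{eq:pert}
\begin{aligned}
 w_t+(F(U)-F(\tU))_x&=(B(U)U_x-B(\tU)\tU_x)_x+\bQ g+\dot XU_x-\cR,\\
 y_t-sy_x&=(\nu(U)z_x-\nu(\tU)\bar z_x)_x-g+\dot Xz_x-\cR^z .
\end{aligned}
\end{equation}
If $w$ is uniformly small, then $g=0$ for large positive $x$, and
$|g|\le C(|y|+e^{-4k|x|}|w|)$ everywhere.

Fix a real vector $\zeta\in C_c^\infty(\R)$ with $\int\zeta\cdot\bar U_x=1$. We
determine $X(t)$ by
\begin{equation}\label{eq:orth}
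 \int\zeta\cdot w=0 .
\end{equation}
By the implicit function theorem this defines a $C^1$ function as long as
$\|\bw\|_{H^1}+\tau^{-1}$ is small. Testing \eqref{eq:pert} with $\zeta$ shows
that $|\dot X|\le C(\|\bw\|_{H^1}+\tau^{-1})$.

Define
\begin{equation}\label{eq:W}
 W(x,t)=-\int_x^\infty l\cdot(w+\bQ y)\,dx',\qquad
 Y=W+(l\cdot J)X(t)-3d\log\tau .
\end{equation}

\begin{lemma}\label{lem:Y}
Let $\|\bw\|_{H^1}$ be small, and let $\Theta$ be given by \eqref{eq:dipole}. On
$x<0$,
\begin{equation}\label{eq:Y}
 Y_t+\Theta Y_x-dY_{xx}=\mathfrak f+\mathfrak g_x,\qquad
 \mathfrak g=l\cdot B(U_m)w_\perp,
\end{equation}
where
\begin{multline}\label{eq:f}
 |\mathfrak f|\le C\big[\,|w|(|w|+|\wpar_x|+|\dot X|)
 +n(|w_\perp|+|\wpar_x|+|\dot X|+\tau^{-1})\\
 +n^2|w|+(1+n)|y|+|y_x|\,\big].
\end{multline}
\end{lemma}

\begin{proof}
Integrating the conservation law for $U+\bQ z$ from $x$ to $+\infty$ gives
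\[
 W_t+l\cdot(\cF(U,z)-\cF(\tU,\bar z))+G=\dot X\,l\cdot(U+\bQ z-U_+-\bQ).
\]
The right side equals $\dot X(-l\cdot J+O(n+|w|+|y|))$, and $G$ is given by
\eqref{eq:G}. Since $lA(U_m)=0$ and $l\cdot F''[r,r]=1$, formula \eqref{eq:tail}
gives $lA(\tU)=O(n)$ and $l\cdot A(\tU)r=\Theta+O(n^2)$. Both relations also
hold in the corners and behind the fan, where $n\ge c$. Therefore
\begin{align*}
 l\cdot(F(U)-F(\tU))&=\Theta\,l\cdot w+O(n|w_\perp|+n^2|w|+|w|^2),\\
 l\cdot(B(U)U_x-B(\tU)\tU_x)&=d\,l\cdot w_x+\mathfrak g_x
 +O\big((n+|w|)|\wpar_x|+n^2|w|\big).
\end{align*}
The reactant flux contributes $O(|y|+|y_x|+n^2|w|)$. It remains to insert
$l\cdot w=Y_x-(l\cdot\bQ)y$.
\end{proof}

\subsection{Cole--Hopf conjugation}

For $|x|\sim\sqrt\tau$, the term $\Theta Y_x$ has the same order as the
diffusion. Following \cite{LWSX}, we remove it by setting $Z=\phi Y$. Since
$\phi_t=d\phi_{xx}$ and $2d\phi_x+\Theta\phi=0$,
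\begin{equation}\label{eq:Z}
 Z_t-dZ_{xx}=\phi\,(\mathfrak f+\mathfrak g_x)\quad(x<0),\qquad Z(0,t)=0 .
\end{equation}
For $\tau<\tau_1$, the function $\phi(x,\tau_1-\tau)$ solves the backward
Dirichlet problem. The product $\phi(x,\tau)\phi(x,\tau_1-\tau)$ equals, up to a
factor independent of $(x,\tau)$, the probability density
\[
 \rho_h(x)=\frac{x^2e^{-x^2/(4dh)}}{2\sqrt\pi\,(dh)^{3/2}}\quad(x<0),
 \qquad h=h(\tau)=\frac{\tau(\tau_1-\tau)}{\tau_1}.
\]
Pairing \eqref{eq:Z} with this backward solution gives the exact identity
\begin{equation}\label{eq:pairing}
 \frac{d}{d\tau}\int_{-\infty}^0\rho_{h(\tau)}Y\,dx=\Phi(\tau,h(\tau)),\qquad
 \Phi(\tau,h):=\int_{-\infty}^0
 (\rho_h\mathfrak f-\mathfrak g\,\partial_x\rho_h)\,dx .
\end{equation}
For $\tau_1=\infty$ we have $h=\tau$, and the integral on the left is a constant
multiple of $\int_{-\infty}^0|x|Z\,dx$. It is the coefficient of the dipole mode
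$\phi$ in $Z$.

\section{Weighted entropy inequality and the linearized operator}
\label{sec:linear}

\subsection{The weighted inequality}

Let $\eta_*=\eta(U)-\eta(\tU)-\nabla\eta(\tU)\cdot w$. For a weight $a(x,t)>0$
put $\alpha=a_x/a$, $\beta=a_t/a$ and
\[
 \cP=\tfrac12\big(H\tU_x\cdot F''[w,w]-\alpha\,w\cdot HAw-\beta\,w\cdot Hw\big),
\]
where $H$, $A$ and $F''$ are evaluated at $\tU$.

\begin{lemma}\label{lem:entropy}
If $\|w\|_\infty$ is small, then
\begin{equation}\label{eq:entropy}
\begin{aligned}
 \frac d{dt}\int a\eta_*+\int a\big(c_0|\wpar_x|^2+\cP\big)
 \le C_0\int a\Big[&(\alpha^2+|\tU_x|^2+|\cS|)|w|^2
 +(|\alpha|+|\beta|+|\tU_x|)|w|^3\\
 &+|w|(|g|+|\cR|)+|\dot X|(|\tU_x||w|+|\alpha||w|^2)\Big].
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $\Psi$ be the entropy flux, $\nabla\Psi=\nabla\eta\,A$. Put
\begin{gather*}
 e=\nabla\eta(U)-\nabla\eta(\tU),\qquad
 \Psi_*=\Psi(U)-\Psi(\tU)-\nabla\eta(\tU)\cdot(F(U)-F(\tU)),\\
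 F_*=F(U)-F(\tU)-Aw,\qquad \mathcal V=B(U)U_x-B(\tU)\tU_x .
\end{gather*}
By \eqref{eq:pert} and the symmetry of $HA$,
\[
 \partial_t\eta_*+\partial_x\Psi_*+H\tU_x\cdot F_*
 =(e-Hw)\cdot\cS+e\cdot(\mathcal V_x+\bQ g-\cR)
 +\dot X(\partial_x\eta_*+H\tU_x\cdot w).
\]
Multiply by $a$ and integrate. Up to $O(|w|^3)$, the quantities $\eta_*$,
$\Psi_*$ and $F_*$ equal $\frac12w\cdot Hw$, $\frac12w\cdot HAw$ and
$\frac12F''[w,w]$. Since $\mathcal V_1=0$ and $H$ is block diagonal,
\[
 a^{-1}(ae)_x\cdot\mathcal V=w_x\cdot(HB)(U)w_x
 +O\big((|\alpha|+|\tU_x|)|w|(|\wpar_x|+|\tU_x||w|)\big).
\]
Young's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:coercive}
Let $\alpha\ge0$, $m=2d/x^2+q_x$ and $w^\flat=w-(l(\tU)\cdot w)r(\tU)$. There is
$x_0=x_0(\sigma)$ such that, for $x\le-x_0$,
\begin{equation}\label{eq:rear}
 2\cP\ge\Big[\Big(1-\frac\sigma2\Big)m-\beta-\alpha q-C_0\alpha\varrho
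 -C_0\tau^{-2}\Big]w\cdot Hw+(c_0\alpha-Cm)|w^\flat|^2,
\end{equation}
and, for $x\ge x_0$,
\begin{equation}\label{eq:ahead}
 2\cP\ge(c_0\alpha-C_0|\beta|-C_0e^{-4kx})|w|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The splitting of $w$ into $w^\flat$ and a multiple of $r(\tU)$ is
$H$-orthogonal, and $\lambda$ is the largest eigenvalue of $A$. Hence
$w\cdot HAw\le\lambda(\tU)\,w\cdot Hw-c_0|w^\flat|^2$. By \eqref{eq:tail},
\[
 \lambda(\tU)=q+O(\varrho),\qquad
 \tU_x=m\,r(\tU)+O(m\varrho\log|x|+\tau^{-2}).
\]
At each state, $Hr=(r\cdot Hr)l$ and $l\cdot F''[r,r]=1$. Thus
$Hr(\tU)\cdot F''[w,w]=w\cdot Hw+O(|w||w^\flat|)$. Young's inequality gives
\eqref{eq:rear} for large $x_0$. Inequality \eqref{eq:ahead} holds because $HA$
is negative definite at $U_+$.
\end{proof}

For the reactant we use the weight $b=\cosh kx$. Multiply its equation in
\eqref{eq:pert} by $by$. The coefficient of $y^2$ on the left is
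$\omega(U)b+(s+\dot X)b_x/2$. For small $k$ and $\dot X$, this is at least $ckb$
outside a bounded interval, because of (H2) on the left and of $s>0$ on the
right. The cross term $\nu b_xyy_x$ costs $O(k^2)by^2$. We fix $k$ small and
obtain
\begin{equation}\label{eq:reactant}
 \frac d{dt}\int by^2+c\int b(y^2+y_x^2)
 \le C\int e^{-k|x|}|\bw|^2+C(\dot X^2+\tau^{-2}).
\end{equation}
We also take $k$ so small that, for $\alpha=k$, the term $c_0\alpha$ in
\eqref{eq:ahead} is at least four times the term $C_0\alpha^2$ in
\eqref{eq:entropy}.

Let $a_\sigma$ be smooth with $a_\sigma'>0$, equal to $|x|^{-\sigma}$ for
$x\le-1$ and to $e^{kx}$ for $x\ge1$. For any weight $a$ set
\[
 \cD[a]=\int a\big(|\wpar_x|^2+\varrho^2|w|^2+\varrho|w_\perp|^2\big)
 +\int b(|y|^2+|y_x|^2).
\]

\subsection{The linear estimate}

Consider
\begin{equation}\label{eq:lin}
 \bw_t=\cL\bw+\xi(t)\bU_x+\mathbf f+\mathbf h_x,\qquad\int\zeta\cdot w=0,
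\end{equation}
with $\mathbf f=(f,f^z)$ and $\mathbf h=(h,h^z)$, where $h_1=0$. We measure the
forcing by
\[
 \cM=\int a_{2\sigma}\big(\varrho^{-2}|l\cdot f|^2+\varrho^{-1}|f|^2+|h|^2\big)
 +\int b(|f^z|^2+|h^z|^2).
\]
Let $\mathcal X=L^2(a_{2\sigma}dx)\times L^2(b\,dx)$.

\begin{proposition}\label{prop:linear}
If $\sigma_0$ is small, every solution $\bw\in C([-1,t_1];\mathcal X)$ of
\eqref{eq:lin} with $\bw(-1)=0$ and $\cD[a_{2\sigma}]\in L^1(-1,t_1)$ satisfies
\[
 \int_{-1}^{t_1}\big(\cD[a_{2\sigma}]+\xi^2\big)\,dt\le C\int_{-1}^{t_1}\cM\,dt,
\]
with $C$ independent of $t_1$.
\end{proposition}

\begin{proof}
In this proof $\cD=\cD[a_{2\sigma}]$.

\emph{Step 1: coercivity up to compact terms.}
We use the quadratic parts of the preceding computations, with $\tU=\bar U$,
$q=0$, $\tau=\infty$ and $a=a_{2\sigma}$. For $x\le-x_0$ we have
$\alpha=2\sigma/|x|$ and $m=2d/x^2$. So $m$ dominates
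$C_0(\alpha\varrho+\alpha^2+|\bar U_x|^2+|\cS|)$ if $\sigma_0$ is small and
$x_0$ is large. Also $c_0\alpha$ dominates $Cm$ for large $x_0$, and
$w^\flat=w_\perp+O(\varrho|w|)$. For $x\ge x_0$ we use \eqref{eq:ahead}. The
reaction term is at most $\varepsilon by^2+C_\varepsilon e^{-k|x|}|w|^2$ for any
$\varepsilon>0$. For the forcing we use $h_1=0$ and
\[
 |H(\bar U)w\cdot f|\le C(|w||l\cdot f|+|w_\perp||f|+\varrho|w||f|).
\]
Terms with the weight $e^{-k|x|}$ are absorbed outside a bounded interval
$[-x_1,x_1]$. Thus the weighted energy $E$ satisfies
\begin{equation}\label{eq:lin1}
 E'+c\cD\le C_1\int_{|x|\le x_1}|\bw|^2+C(\xi^2+\cM).
\end{equation}

We remove $w_1$ from the right side with a steep weight, as in \cite{MZ}. Let
$\chi_0'\ge0$ be smooth and compactly supported, with $\chi_0'=1$ on
$[-x_1,x_1]$. Multiply both $a$ and $b$ by $e^{K\chi_0}$. All absorptions leading
to \eqref{eq:lin1} were pointwise in $x$, so they persist with this factor. The
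only new term on the left is $K\chi_0'e^{K\chi_0}$ times minus the energy flux.
Since $A_{11}=-s$ and $H$ is block diagonal, on the support of $\chi_0'$ minus
the flux is at least
\[
 cw_1^2-C(|\wpar|+|y|)(|\bw|+|\wpar_x|+|y_x|+|\mathbf h|),
\]
with constants independent of $K$. Fix $K$ large. We obtain an energy $E$
equivalent to $\|\bw\|_{\mathcal X}^2$ and a bounded interval $I$ such that
\begin{equation}\label{eq:lin2}
 E'+c\cD\le C(\mathcal K+\cM),\qquad
 \mathcal K:=\int_I(|\wpar|^2+|y|^2)+|\xi|^2 .
\end{equation}
Now consider the resolvent problem
\begin{equation}\label{eq:resolvent}
 \Lambda\bw=\cL\bw+\xi\bU_x+\mathbf f+\mathbf h_x,\qquad
 \int\zeta\cdot w=0,\qquad\re\Lambda\ge0,
\end{equation}
with $\bw\in\mathcal X$ and $\cD<\infty$. Applying \eqref{eq:lin2} to the real
and imaginary parts of $e^{\Lambda t}\bw$ gives
\begin{equation}\label{eq:lin3}
 2(\re\Lambda)E+c\cD\le C(\mathcal K+\cM).
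\end{equation}

\emph{Step 2: the homogeneous problem.}
Let $(\bw,\xi)$ solve \eqref{eq:resolvent} without forcing, and assume only that
$\cD<\infty$. We claim that $\bw=0$ and $\xi=0$.

Suppose $\Lambda\ne0$. Then $\bw-\xi\bU_x/\Lambda$ solves the eigenvalue
equation. Since $s\ne0$, this equation is a first-order ODE for
$(w,\wpar_x,y,y_x)$. By \eqref{eq:dissip} and $\omega(U_m)>0$, its limiting
matrix at $-\infty$ is hyperbolic, so the ODE has an exponential dichotomy
there. The condition $\cD<\infty$ excludes exponential growth at $-\infty$ and
gives square integrability at $+\infty$. Hence the solution is in $H^2$. By (S),
$\bw$ is a multiple of $\bU_x$. The constraint gives $\bw=0$, and then $\xi=0$.

Suppose $\Lambda=0$. Let $\cF'\bw$ denote the linearized flux. Integration from
$+\infty$ gives
\[
 \cF'\bw=\xi\,(\bar U+\bQ\bar z-U_+-\bQ).
\]
On $x<0$ we have $|l\cdot\cF'\bw|\le C(\varrho|w|+|\wpar_x|+|y|+|y_x|)$, which
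belongs to $L^2(a_{2\sigma}dx)$. The $l$-component of the right side tends to
$-\xi\,l\cdot J$ as $x\to-\infty$, and $a_{2\sigma}$ is not integrable there.
Since $l\cdot J\ne0$, we get $\xi=0$. Thus $\bw$ solves the linearized profile
ODE. Its limiting matrix at $-\infty$ has exactly one eigenvalue on the
imaginary axis, and that eigenvalue is simple. So, among the solutions that do
not grow exponentially at $-\infty$, the exponentially decaying ones have
codimension one. By \eqref{eq:tail}, $\bU_x$ spans a complement. Hence
$\bw\in H^2$, and we conclude as before.

\emph{Step 3: the resolvent bound.}
We claim that solutions of \eqref{eq:resolvent} satisfy
\begin{equation}\label{eq:lin4}
 \cD+|\xi|^2\le C\cM\qquad\text{uniformly for }\re\Lambda\ge0 .
\end{equation}
If not, there is a sequence with $\cD+|\xi|^2=1$ and $\cM\to0$. By
\eqref{eq:lin3}, $\mathcal K\ge c$ along it. Along a subsequence, $\bw$
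converges weakly in $L^2_{\rm loc}$, $(\wpar,y)$ converges strongly in
$L^2_{\rm loc}$, and $\xi$ converges. The limit $(\bw,\xi)$ is therefore
nonzero. If $\Lambda$ stays bounded, this contradicts Step~2. If
$|\Lambda|\to\infty$, dividing \eqref{eq:resolvent} by $\Lambda$ shows that the
limit of $\bw$ is zero. Testing \eqref{eq:resolvent} with $\zeta$ then shows
$\xi\to0$, again a contradiction.

\emph{Step 4: return to the time domain.}
The symmetrizable hyperbolic--parabolic operator $\cL$ generates a strongly
continuous semigroup on $\mathcal X$. Eliminating $\xi$ by testing with $\zeta$
adds a bounded operator of rank one. Let $\mathcal G$ be the resulting generator
on the subspace $\int\zeta\cdot w=0$.

Fix $\Lambda$ with $\re\Lambda>0$. Suppose that $E=1$ and
$(\Lambda-\mathcal G)\bw\to0$ in $\mathcal X$ along a sequence. The forcing then
contributes $o(1)$ to the energy identity, so \eqref{eq:lin3} holds with $o(1)$
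in place of $\cM$. Hence $\cD$ is bounded and $\mathcal K\ge c$, and the limit
contradicts Step~2. So $\mathcal G$ has no approximate eigenvalue with positive
real part. Boundary points of the spectrum are approximate eigenvalues, and large
real $\Lambda$ are regular. Therefore $(\Lambda-\mathcal G)^{-1}$ is analytic in
$\re\Lambda>0$.

Extend the forcing by zero for $t>t_1$. By density and \eqref{eq:lin2}, we may
assume that it is smooth and compactly supported. The Laplace transform of the
solution then extends analytically to $\re\Lambda>0$, where it satisfies
\eqref{eq:lin4}. The Paley--Wiener and Plancherel theorems give the assertion.
\end{proof}

\section{Decay near the front and extraction of the dipole mode}
\label{sec:decay}

Put
\[
 \ell=\tau^{7/8},\qquad a=a_\sigma(x)\,e^{-P(-x)/\ell},\qquad
 \cE=\int(a\eta_*+by^2),\qquad\cD=\cD[a]+\frac{\cE}{\tau},
\]
and
\[
 \cN(t)^2=\sup_{[0,t]}\|\bw\|_{H^1}^2
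 +\int_0^t\big(\|\bw_x\|^2+\|(\wpar,y)_{xx}\|^2\big)\,dt' .
\]
Imposing \eqref{eq:orth} at $t=0$ requires a shift $X(0)=O(T^{-1/2})$. Hence
\eqref{eq:data} gives $\cE(0)+\cN(0)^2\le CT^{-1}$. Our bootstrap assumptions on
an interval $[0,t_*]$ are
\begin{equation}\label{eq:boot}
 \cN(t)\le T^{-1/8},\qquad
 \mathcal B(t):=\tau^{1-2\sigma}\cE(t)
 +\int_0^t\tau^{1-2\sigma}(\cD+\dot X^2)\,dt'\le1 .
\end{equation}
In time integrals, $\tau$ stands for $T+t'$. Since
$\|w\|_\infty^2\le\|w\|\|w_x\|$, the first assumption implies
\begin{equation}\label{eq:L4}
 \Big(\int_0^{t_*}\|w\|_\infty^4\,dt\Big)^{1/4}\le T^{-1/8}.
\end{equation}

\subsection{The decay estimate}

\begin{proposition}\label{prop:decay}
If \eqref{eq:boot} holds and $T$ is large, then
$\mathcal B(t)\le CT^{-2\sigma}$ on $[0,t_*]$.
\end{proposition}

\begin{proof}
\emph{Step 1: the exterior estimate.}
We show that, for some $x_1$ independent of $T$,
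\begin{equation}\label{eq:ext}
 \cE'+\frac{1-2\sigma}\tau\cE+c\cD
 \le C\Big(\int_{|x|\le x_1}|\bw|^2+\dot X^2+\tau^{-2}
 +\ell^{-1}\|w\|_\infty\cE\Big).
\end{equation}
Apply Lemma~\ref{lem:entropy}. On $x\le q_-\tau+1$ we have
$a(1+|\beta|)\le Ce^{-c\tau^{1/8}}$. So every term, on either side of
\eqref{eq:entropy} or \eqref{eq:ext}, contributes $O(\tau^{-2})$ there.

On $q_-\tau+1\le x\le-x_0$,
\[
 m=\frac{2d}{x^2}+\frac1\tau,\qquad\alpha=\frac\sigma{|x|}+\frac1\ell,\qquad
 \beta=\frac{7|x|}{8\tau\ell}\le-\alpha q .
\]
Use \eqref{eq:rear}, \eqref{eq:S} and $\ell^{-2}=\tau^{-7/4}$. Choose $\sigma_0$
small, then $x_0$ large, and then $T$ large. We find
\[
 \cP-C_0(\alpha^2+|\tU_x|^2+|\cS|)|w|^2
 \ge\frac12\Big(\frac{1-\sigma}\tau+\frac d{x^2}\Big)w\cdot Hw
 +c\varrho|w^\flat|^2 .
\]
Also $\varrho|w_\perp|^2\le C\varrho|w^\flat|^2+C(\varrho^2+\tau^{-1})|w|^2$,
because $\varrho q^2\le C/\tau$. On $x\ge x_0$ we use \eqref{eq:ahead}. The
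terms on $|x|\le x_0$ go to the right side of \eqref{eq:ext}. The reaction term
is treated as in Proposition~\ref{prop:linear}, and we add \eqref{eq:reactant}.

The cubic terms are bounded by $C\int a(\varrho+\ell^{-1})|w|^3$. The part with
$\ell^{-1}$, and the part on $x\le-\ell$, are at most
$C\ell^{-1}\|w\|_\infty\cE$. The part on $x\ge0$ is at most $C\|w\|_\infty\cD$.
On $[-\ell,0]$ we use $|w|\le C(|\wpar|+|w_\perp|)$, which holds because
$r^{\rm p}\ne0$. The contribution of $w_\perp$ is again at most
$C\|w\|_\infty\cD$. Furthermore $a^{-1}\le C\tau^\sigma$ on this interval, and
$\|a^{1/2}\wpar\|_{L^4}^4\le C\cE^{3/2}\cD^{1/2}$. Using $\cE\le\tau\cD$ and
\eqref{eq:boot}, we get
\[
 \int_{-\ell}^0a\varrho|\wpar|^3\le C\tau^{\sigma/2}\cE^{3/4}\cD^{3/4}
 \le C\tau^{\sigma/2+1/4}\cE^{1/2}\cD\le CT^{3\sigma/2-1/4}\cD .
\]
Finally, \eqref{eq:res} and the Cauchy--Schwarz inequality give
\[
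 \int a|w||\cR|\le C\tau^{-1}\cD^{1/2}+C\tau^{-2},\qquad
 \int a(|\tU_x||w|+|\alpha||w|^2)\le C\cD^{1/2}.
\]
This proves \eqref{eq:ext}. Multiply it by $\tau^{1-2\sigma}$ and integrate. By
\eqref{eq:L4}, $\int\ell^{-1}\|w\|_\infty\,dt\le CT^{-1/4}$. Hence
\begin{equation}\label{eq:ext2}
 \mathcal B(t)\le CT^{-2\sigma}+C\mathcal I(t),\qquad
 \mathcal I(t):=\int_0^t\tau^{1-2\sigma}
 \Big(\int_{|x|\le x_1}|\bw|^2+\dot X^2\Big)dt' .
\end{equation}

\emph{Step 2: the interior estimate.}
Let $\chi$ be smooth, equal to $1$ on $[-L,L]$ and to $0$ outside $[-2L,2L]$,
with $|\chi'|\le C/L$. Here $L>x_1$ is so large that $[-L,L]$ contains the
support of $\zeta$. We take $T$ so large that $\ell\ge2L$. Only constants
written $C_L$ depend on $L$.

The function $\tau^{1/2-\sigma}\chi\bw$ solves \eqref{eq:lin} with
$\xi=\tau^{1/2-\sigma}\dot X$. Its forcing is $\tau^{1/2-\sigma}$ times the sum
of three parts.

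The first part is the commutator $\chi\cL\bw-\cL(\chi\bw)$. Its gas components
are
\[
 f=\chi'\big(A(\bar U)w-B(\bar U)w_x-B'(\bar U)[w]\bar U_x\big),\qquad
 h=-\chi'B(\bar U)w .
\]
On $[-2L,-L]$ we have $|l\cdot A(\bar U)w|\le C\varrho|w|$ and
$|A(\bar U)w|\le C(|w_\perp|+\varrho|w|)$. Thus
\[
 \varrho^{-2}|l\cdot f|^2+\varrho^{-1}|f|^2+|h|^2
 \le C(|\wpar_x|^2+\varrho^2|w|^2+\varrho|w_\perp|^2),\qquad
 a_{2\sigma}\le CL^{-\sigma}a .
\]
On $[L,2L]$, and in the reactant component, the factor $\chi'$ gives a gain
$L^{-2}$. So this part has $\cM\le CL^{-\sigma}\cD$.

The second part is $(\chi-1)\dot X\bU_x$. By Lemma~\ref{lem:profile}, it has
$\cM\le CL^{-1}\dot X^2$.

The third part collects the nonlinear terms, the terms containing $\tU-\bar U$,
the residuals, and the derivative of the time weight. It is supported in
$[-2L,2L]$, and $h_1=0$ because $F_1$ is linear. By \eqref{eq:pert},
\[
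 |\mathbf f|+|\mathbf h|\le
 C_L(\|\bw\|_\infty+\tau^{-1})(|\bw|+|\wpar_x|+|y_x|)
 +C|\dot X||\bw_x|+C_L\tau^{-1}.
\]
By \eqref{eq:boot}, it has $\cM\le C_LT^{-1/4}(\cD+\dot X^2)+C_L\tau^{-2}$.

For $-1\le t\le0$, extend the function by $(1+t)T^{1/2-\sigma}\chi\bw(0)$ with
$\xi=0$. The corresponding forcing has
$\cM\le C_LT^{1-2\sigma}\|\bw(0)\|_{H^1}^2\le C_LT^{-2\sigma}$.
Proposition~\ref{prop:linear} now gives
\[
 \mathcal I(t)\le(CL^{-\sigma}+C_LT^{-1/4})\mathcal B(t)+C_LT^{-2\sigma}.
\]
Insert this in \eqref{eq:ext2}, fix $L$ large, and then take $T$ large.
\end{proof}

\subsection{Extraction of the dipole mode}

\begin{proposition}\label{prop:shift}
If \eqref{eq:boot} holds for all $t\ge0$, then \eqref{eq:main-shift} holds.
\end{proposition}

\begin{proof}
We use $\tau$ as the time variable, and constants may now depend on the
solution. Put $\mathfrak d=\cD^{1/2}+|\dot X|+\tau^{-1}$. By \eqref{eq:boot},
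\begin{equation}\label{eq:dyadic}
 \int_{S}^{2S}\mathfrak d^2\,d\tau\le CS^{-1+2\sigma}\qquad(S\ge T).
\end{equation}
We first show that the function $\Phi$ in \eqref{eq:pairing} satisfies
\begin{equation}\label{eq:Phi}
 |\Phi(\tau,h)|+h|\partial_h\Phi(\tau,h)|
 \le Ch^{-1/2}\tau^{2\sigma}\mathfrak d(\tau),\qquad\tfrac12\le h\le\tau .
\end{equation}
Let $\hat\rho=x^2h^{-3/2}e^{-x^2/(8dh)}$ on $x<0$ and $\hat\rho=0$ on $x>0$. The
left side of \eqref{eq:Phi} is at most $C\int\hat\rho(|\mathfrak f|+n|w_\perp|)$.
For $x<0$ and $j=0,1,2$,
\[
 \hat\rho\,n^j\le Ch^{-\frac{1+j}2}(\log\tau)^je^{-\frac{x^2}{16dh}},\qquad
 a^{-1}\le C\tau^{\sigma/2}e^{\frac{x^2}{64dh}},\qquad
 \varrho^{-1}\le Ch^{1/2}e^{\frac{x^2}{64dh}} .
\]
Since $\cE\le\min(\tau^{2\sigma-1},\tau\cD)$, the Cauchy--Schwarz inequality
bounds the terms of \eqref{eq:f} as follows:
\begin{align*}
 \int\hat\rho\,|w|(|w|+|\wpar_x|)
 &\le Ch^{-1/2}\tau^{\sigma/2}\cE^{1/2}(\tau\cD)^{1/2}
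 \le Ch^{-1/2}\tau^{3\sigma/2}\cD^{1/2},\\
 \int\hat\rho\,\big(n|w_\perp|+n|\wpar_x|+n^2|w|\big)
 &\le Ch^{-1/2}\tau^{\sigma/4}(\log\tau)^2\cD^{1/2},\\
 \int\hat\rho\,\big(|\dot X||w|+n|\dot X|+n\tau^{-1}\big)
 &\le Ch^{-1/2}(\log\tau)(|\dot X|+\tau^{-1}),\\
 \int\hat\rho\,\big((1+n)|y|+|y_x|\big)&\le Ch^{-1/2}(\log\tau)\cD^{1/2}.
\end{align*}
This proves \eqref{eq:Phi}.

By \eqref{eq:dyadic} and \eqref{eq:Phi},
$\int_S^{2S}|\Phi(\tau,\tau)|\,d\tau\le CS^{-1/2+3\sigma}$. Hence the dipole
coefficient has the limit
\[
 Y_\infty=\int_{-\infty}^0\rho_TY|_{\tau=T}\,dx
 +\int_T^\infty\Phi(\tau,\tau)\,d\tau .
\]

Fix $\tau_*\ge2T$, take $\tau_1=\tau_*+1$, and integrate \eqref{eq:pairing} over
$[T,\tau_*]$. On this interval $\frac12\le h(\tau)\le\tau$. We compare the
result with $Y_\infty$. Since $\tau-h(\tau)=\tau^2/\tau_1$, the initial terms
differ by $O(\tau_*^{-1})$. For $\tau\le\tau_*/2$ we have $h(\tau)\ge\tau/2$, so
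\[
 \int_T^{\tau_*/2}|\Phi(\tau,h(\tau))-\Phi(\tau,\tau)|\,d\tau
 \le\frac C{\tau_*}\int_T^{\tau_*/2}\tau^{1/2+2\sigma}\mathfrak d\,d\tau
 \le C\tau_*^{-1/2+3\sigma}.
\]
For $\tau\ge\tau_*/2$ we have $h(\tau)\ge(\tau_1-\tau)/3$, so
\[
 \int_{\tau_*/2}^{\tau_*}|\Phi(\tau,h(\tau))|\,d\tau
 +\int_{\tau_*/2}^\infty|\Phi(\tau,\tau)|\,d\tau
 \le C\tau_*^{-1/2+3\sigma}(\log\tau_*)^{1/2}.
\]
At $\tau=\tau_*$ we have $h\in[\frac12,1]$. Hence
$\int_{-\infty}^0\rho_h|W|\,dx\le C\cE^{1/2}\le C\tau_*^{-1/2+\sigma}$. Since
$\rho_h$ has mass one, \eqref{eq:W} now gives
\[
 (l\cdot J)X(\tau_*-T)-3d\log\tau_*=Y_\infty+O(\tau_*^{-1/2+4\sigma}).
\]
This is \eqref{eq:main-shift} with $X_\infty=Y_\infty/(l\cdot J)$.
\end{proof}

\section{Uniform energy estimate and completion of the proof}\label{sec:energy}

\subsection{The uniform estimate}

\begin{proposition}\label{prop:energy}
If \eqref{eq:boot} holds and $T$ is large, then $\cN(t_*)^2\le CT^{-3/8}$.
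\end{proposition}

\begin{proof}
The symbols $\cE$ and $\cD$ keep their meaning from Section~\ref{sec:decay}.

\emph{Step 1: the $L^2$ estimate.}
Apply Lemma~\ref{lem:entropy} with the weight $e^{Kq}$, which is bounded above
and below. Then $\alpha=Kq_x$, and $\beta+\alpha q=O(\tau^{-2})$ by
\eqref{eq:q}. Fix $K$ with $c_0K\ge C$, where these are the constants in
\eqref{eq:rear}. On $x\le-\ell$ we have $m=q_x+O(\ell^{-2})$, and therefore
\[
 \cP\ge cq_x|w|^2-C\tau^{-7/4}|w|^2 .
\]
In this region, the first two terms on the right of \eqref{eq:entropy} are at
most $C(\tau^{-7/4}+\|w\|_\infty q_x)|w|^2$. On $x\ge-\ell$, those terms and
$|\cP|$ are at most $C(\varrho^2+\tau^{-1})|w|^2$, whose integral there is at
most $C\tau^\sigma\cD$. Furthermore,
\[
 \int|w||g|\le C\cD,\qquad\int|w||\cR|\le\frac{C\|w\|_\infty}{\tau},\qquad
 \int(|\tU_x||w|+\alpha|w|^2)\le C\cD^{1/2}+\frac{C\|w\|}{\tau^{1/2}}.
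\]
Thus
\[
 \frac d{dt}\int e^{Kq}\eta_*+c\|\wpar_x\|^2
 \le C\Big(\tau^\sigma\cD+\dot X^2+\tau^{-7/4}\|w\|^2
 +\frac{|\dot X|\|w\|}{\tau^{1/2}}+\frac{\|w\|_\infty}\tau\Big).
\]
By \eqref{eq:boot} and \eqref{eq:L4}, the time integral of the right side is at
most $C(T^{3\sigma-1}+T^{\sigma-5/8}+T^{-3/8})$. The reactant is controlled by
$\cE$ and $\cD$. Hence
\begin{equation}\label{eq:L2}
 \sup_{[0,t_*]}\|\bw\|^2+\int_0^{t_*}\|(\wpar,y)_x\|^2\,dt\le CT^{-3/8}.
\end{equation}

\emph{Step 2: the derivative of $v$.}
Let $f=\dot X\tU_x-\cR$ and $\mathfrak d=\cD^{1/2}+|\dot X|+\tau^{-1}$. Lemmas
\ref{lem:profile} and \ref{lem:residual} give
\begin{equation}\label{eq:lower}
 \|f\|+\|f_{1,x}\|+\|g\|+\big\|(|\tU_x|+|\tU_{xx}|+e^{-k|x|})w\big\|
 \le C\mathfrak d,\qquad
 \int_0^{t_*}\mathfrak d^2\,dt\le CT^{2\sigma-1}.
\end{equation}
We follow Kanel' \cite{Kanel}. Write $\tU=(\tilde v,\tilde u,\dots)$,
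$\partial=\partial_t-(s+\dot X)\partial_x$ and
$\varpi=\partial_x\log(v/\tilde v)$. The mass and momentum equations give
\[
 \partial\log\frac v{\tilde v}=\frac{u_x}v-\frac{\tilde u_x-f_1}{\tilde v},
 \qquad
 \partial(\mu\varpi-w_2)=(p(U)-p(\tU))_x-f_2+\mu\Big(\frac{f_1}{\tilde v}\Big)_x.
\]
Here $(p(U)-p(\tU))_x=vp_v\varpi+O(|\wpar_x|+|\tU_x||w|)$, with $p_v<0$.
Multiply the second identity by $\varpi$, and use the first to evaluate
$\int w_2\,\partial\varpi=-\int w_{2,x}\,\partial\log(v/\tilde v)$. This yields
\[
 \frac d{dt}\int\Big(\frac\mu2\varpi^2-\varpi w_2\Big)+c\|\varpi\|^2
 \le C(\|\wpar_x\|^2+\mathfrak d^2).
\]
Since $w_{1,x}=v\varpi+O(|\tU_x||w|)$, \eqref{eq:L2} and \eqref{eq:lower} give
\begin{equation}\label{eq:vx}
 \sup_{[0,t_*]}\|w_{1,x}\|^2+\int_0^{t_*}\|\bw_x\|^2\,dt\le CT^{-3/8}.
\end{equation}

\emph{Step 3: the parabolic derivatives.}
Let $\mathbf p=(\wpar,y)$. By \eqref{eq:pert} and \eqref{eq:lower},
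\[
 \|\mathbf p_t-\mathbf B(U)\mathbf p_{xx}\|
 \le C\|\bw_x\|(1+\|\mathbf p_x\|_\infty)+C\mathfrak d,
\]
where $\mathbf B$ is lower triangular with positive diagonal. Choose a constant
positive diagonal matrix $S$ such that the symmetric part of $S\mathbf B(U)$ is
uniformly positive. Test with $-S\mathbf p_{xx}$, and use
$\|\mathbf p_x\|_\infty^2\le\|\mathbf p_x\|\|\mathbf p_{xx}\|$ and
$\|\bw_x\|\le1$. We get
\begin{equation}\label{eq:px}
 \frac d{dt}\int\mathbf p_x\cdot S\mathbf p_x+c\|\mathbf p_{xx}\|^2
 \le C(\|\bw_x\|^2+\mathfrak d^2).
\end{equation}
Integrating and using \eqref{eq:L2}--\eqref{eq:vx} proves the proposition.
\end{proof}

\subsection{Bootstrap and continuation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The standard local theory in Lagrangian coordinates (see \cite{Kanel,GQChen})
gives a unique local solution with $\bw\in C_tH^1$ and $(\wpar,y)\in L^2_tH^2$.
It continues as long as $\|\bw\|_{H^1}$ stays bounded and $v,\theta$ stay away
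from zero. On bounded time intervals, the exponential weights in
\eqref{eq:data} are propagated by the $L^2$ estimate with truncated weights and
Gronwall's inequality.

For large $T$, both inequalities in \eqref{eq:boot} are strict at $t=0$. By
Propositions \ref{prop:decay} and \ref{prop:energy}, they hold with half their
right sides on every interval on which they hold. So the solution is global and
\eqref{eq:boot} holds for all $t$. This gives the first bound in
\eqref{eq:main-decay}. The third follows because $a\ge c\tau^{-\sigma}$ on
$x\ge-\ell$.

The mass equation gives
$\frac d{dt}\|w_{1,x}\|^2\le C(\|\bw_x\|^2+\|\wpar_{xx}\|^2+\mathfrak d^2)$. By
this and \eqref{eq:px}, the function
$\|w_{1,x}\|^2+\int\mathbf p_x\cdot S\mathbf p_x$ is integrable in time, and its
derivative is bounded above by an integrable function. Hence $\|\bw_x(t)\|\to0$,
and so $\|\bw(t)\|_\infty\to0$. The remaining assertions are
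Proposition~\ref{prop:shift} and Lemma~\ref{lem:constants}.
\end{proof}

\appendix
\section{Spectral stability of weak sonic shocks}\label{app}

We prove Theorem~\ref{thm:psys}. Write $v_m=v_*+\epsilon$, $p_3=p'''(v_*)$ and
$\Pi(v)=p(v_m)-p(v)-s^2(v-v_m)$. Constants in this appendix are independent of
$\epsilon$, and $^*$ as a superscript denotes complex conjugation.

\subsection{The profile}

The profile equations are $\bar u=u_m-s(\bar v-v_m)$ and
$\mu s\bar v_x=\bar v\,\Pi(\bar v)$. The function
$\epsilon^{-3}\Pi(v_*+\epsilon\Upsilon)$ has a double zero at $\Upsilon=1$. As
$\epsilon\to0$, it converges smoothly to
$-\frac16p_3(\Upsilon-1)^2(\Upsilon+2)$. Hence there is a profile
$\bar v=v_*+\epsilon\Upsilon(\epsilon^2x)$ with $\Upsilon(0)=0$, where
$\Upsilon$ decreases from $1$ to a simple zero near $-2$. It satisfies (H1),
with $\lambda(U_+)\le-c\epsilon^2$. Both $\cs'(v_m)$ and $v_+-v_m$ have the sign
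of $-\epsilon$. Thus the formula in Theorem~\ref{thm:psys} follows from
Lemma~\ref{lem:constants}.

For $\Lambda=0$, an $H^2$ solution of the eigenvalue problem solves the
linearized profile ODE, which is scalar. It is therefore a multiple of
$\bar U_x$. It remains to exclude eigenvalues with $\re\Lambda\ge0$ and
$\Lambda\ne0$.

\subsection{A uniform estimate for eigenfunctions}

By \eqref{eq:dissip}, such an eigenfunction decays exponentially. At $+\infty$
its rate is at least $c\epsilon^2$. Indeed, let $e^{\varsigma x}\hat w$ be a
mode at $U_+$ with $\re\varsigma<0$. Pairing with $H\hat w$ gives
$0\le\re\Lambda\le\lambda(U_+)|\re\varsigma|+C|\re\varsigma|^2$.

Take $\epsilon^2x$ as the new space variable, and replace $\Lambda$ by
$\epsilon^4\Lambda$. Put
\[
 \bar\mu=\mu/\bar v,\qquad
 M=\epsilon^{-2}\big(\Pi'(\bar v)+\Pi(\bar v)/\bar v\big).
\]
As a function of $\Upsilon$, the coefficient $M$ vanishes at $1$ and converges
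smoothly to $\frac12p_3(1-\Upsilon^2)$. Also $1-\Upsilon$ is comparable to
$1/|x|$ as $x\to-\infty$. Thus $|M|\le C\varrho$, and $M'\ge c/x^2$ for
$x\le-x_0$. For $x\ge x_0$ we have $M\le-c$, and $M'$ decays exponentially.

Fix a nonnegative, nonzero $\zeta\in C_c^\infty(\R)$. Add to the eigenfunction a
multiple of the translation mode $(\Upsilon',-s\Upsilon')$, so that the sum
$(\varphi,\psi)$ satisfies $\int\zeta(\psi-s\varphi)=0$. Let $\xi$ be $\Lambda$
times this multiple, and put $\Omega=\psi+s\varphi$. Then
\begin{equation}\label{eq:A1}
 \Lambda\varphi-\xi\Upsilon'=\epsilon^{-2}\Omega',\qquad
 \Lambda\psi+s\xi\Upsilon'=\epsilon^{-2}s\Omega'+(M\varphi+\bar\mu\psi')',
\end{equation}
and consequently
\begin{equation}\label{eq:A2}
 \Lambda(\psi-s\varphi)+2s\xi\Upsilon'=(M\varphi+\bar\mu\psi')'.
\end{equation}
Let $a=a_\sigma$ in the new variable, with small $\sigma$ and $k$ independent of
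$\epsilon$. Multiply the equations \eqref{eq:A1} by $as^2\varphi^*$ and
$a\psi^*$, and insert $\varphi=(\Omega-\psi)/s$ in the term $M\varphi$. Taking
real parts, we get
\begin{multline*}
 \frac s{2\epsilon^2}\int a'|\Omega|^2+\int a\bar\mu|\psi'|^2
 +\frac1{2s}\int(aM'-a'M)|\psi|^2\\
 \le C\int\Big(a'|\psi||\psi'|+|M||\Omega||(a\psi)'|
 +|\xi|\,a|\Upsilon'|(|\psi|+|\Omega|)\Big).
\end{multline*}
Outside a bounded interval, $aM'-a'M$ is at least $ca\varrho^2$ and dominates
$C(a')^2/a$. Since $a'\ge ca\varrho$, the terms with $\Omega$ are absorbed for
small $\epsilon$. Therefore, for a fixed $x_1$,
\begin{equation}\label{eq:A3}
 \epsilon^{-2}\int a\varrho|\Omega|^2+\int a(|\psi'|^2+\varrho^2|\psi|^2)
 \le C\Big(\int_{|x|\le x_1}|\psi|^2+|\xi|^2\Big).
\end{equation}

\subsection{Passage to the scalar limit}

Suppose that eigenfunctions exist along a sequence $\epsilon\to0$. By
\eqref{eq:A3}, the bracket on its right side is nonzero, and we normalize it to
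$1$. Along a subsequence, $\xi$ converges, $\psi$ converges weakly in
$H^1_{\rm loc}$, and $\Omega\to0$ in $L^2_{\rm loc}$. The limit $(\psi,\xi)$ is
nonzero and satisfies $\int\zeta\psi=0$ and
$\int a(|\psi'|^2+\varrho^2|\psi|^2)<\infty$.

If $|\Lambda|\to\infty$, then \eqref{eq:A2} gives $\psi=0$, and testing it with
$\zeta$ gives $\xi=0$. So we may assume that $\Lambda$ converges. Keep the same
letters for the limits and put $\mu_*=\mu/v_*$. The limiting profile satisfies
$s\mu_*\Upsilon''=M\Upsilon'$, and \eqref{eq:A2} becomes
\[
 2\Lambda\psi+2s\xi\Upsilon'=(\mu_*\psi'-M\psi/s)'
 =\mu_*\big(\Upsilon'(\psi/\Upsilon')'\big)'.
\]

If $\Lambda=0$, integration from $+\infty$ gives
$2s\xi(\Upsilon+2)=\mu_*\psi'-M\psi/s$. The right side is in $L^2(a\,dx)$, while
the left side tends to $6s\xi$ at $-\infty$. Hence $\xi=0$, and $\psi$ is a
multiple of $\Upsilon'$.

If $\Lambda\ne0$, then $\chi=\psi+s\xi\Upsilon'/\Lambda$ solves the equation
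with $\xi=0$. At $-\infty$ the limiting equation $2\Lambda\chi=\mu_*\chi''$ is
hyperbolic, so $\chi$ decays exponentially. At $+\infty$, $|\Upsilon'|$ is
comparable to $e^{-\varkappa x}$ for some $\varkappa>0$, and the exponents solve
$\mu_*\varsigma(\varsigma+\varkappa)=2\Lambda$. One has positive real part, and
the other has real part less than $-\varkappa$. Hence
$\chi,\chi'=O(e^{-\varkappa x})$. We may therefore multiply by
$\chi^*/|\Upsilon'|$ and integrate:
\[
 2\Lambda\int\frac{|\chi|^2}{|\Upsilon'|}
 =-\mu_*\int|\Upsilon'|\,\big|(\chi/\Upsilon')'\big|^2 .
\]
Since $\Lambda\notin(-\infty,0]$, we get $\chi=0$. Again $\psi$ is a multiple of
$\Upsilon'$.

In both cases the condition $\int\zeta\psi=0$ gives $\psi=0$, and then $\xi=0$.
This contradiction proves (S), and with it Theorem~\ref{thm:psys}. \qed

\begin{thebibliography}{99}

\bibitem{AS} M. Avery and A. Scheel, \emph{Universal selection of pulled
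fronts}, Commun. Amer. Math. Soc. \textbf{2} (2022), 172--231.

\bibitem{Bramson} M. Bramson, \emph{Convergence of solutions of the Kolmogorov
equation to travelling waves}, Mem. Amer. Math. Soc. \textbf{44} (1983), no.~285.

\bibitem{GQChen} G.-Q. Chen, \emph{Global solutions to the compressible
Navier--Stokes equations for a reacting mixture}, SIAM J. Math. Anal.
\textbf{23} (1992), 609--634.

\bibitem{Chen} L. Chen, \emph{Time-decay rates toward a
rarefaction-contact-shock composite wave for the one-dimensional
Navier--Stokes--Fourier equations}, arXiv:2611.23912.

\bibitem{Dafermos} C. M. Dafermos, \emph{The second law of thermodynamics and
stability}, Arch. Rational Mech. Anal. \textbf{70} (1979), 167--179.

\bibitem{Gardner} R. A. Gardner, \emph{On the detonation of a combustible gas},
Trans. Amer. Math. Soc. \textbf{277} (1983), 431--468.

\bibitem{GS} I. Gasser and P. Szmolyan, \emph{A geometric singular perturbation
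analysis of detonation and deflagration waves}, SIAM J. Math. Anal. \textbf{24}
(1993), 968--986.

\bibitem{Goodman} J. Goodman, \emph{Nonlinear asymptotic stability of viscous
shock profiles for conservation laws}, Arch. Rational Mech. Anal. \textbf{95}
(1986), 325--344.

\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre and L. Ryzhik, \emph{A
short proof of the logarithmic Bramson correction in Fisher--KPP equations},
Netw. Heterog. Media \textbf{8} (2013), 275--289.

\bibitem{HST} G. Henkin, A. Shananin and A. Tumanov, \emph{Estimates for
solutions of Burgers type equations and some applications}, arXiv:math/0411158.

\bibitem{Howard} P. Howard, \emph{Nonlinear stability of degenerate shock
profiles}, Differential Integral Equations \textbf{20} (2007), 515--560.

\bibitem{HWZ} F. Huang, Y. Wang and J. Zhang, \emph{Time-asymptotic stability of
composite waves of degenerate Oleinik shock and rarefaction for non-convex
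conservation laws}, arXiv preprint, 2024.

\bibitem{Kanel} Ya. I. Kanel', \emph{On a model system of equations of
one-dimensional gas motion}, Differ. Uravn. \textbf{4} (1968), 721--734.

\bibitem{KVW} M.-J. Kang, A. Vasseur and Y. Wang, \emph{Time-asymptotic
stability of generic Riemann solutions for compressible Navier--Stokes--Fourier
equations}, Arch. Ration. Mech. Anal. \textbf{249} (2025).

\bibitem{LWSX} R. Li, G. Wang, X. Song and L. Xu, \emph{Limiting pointwise decay
for the compressible isentropic Navier--Stokes equations}, arXiv:2609.11707.

\bibitem{LiuYing} T.-P. Liu and L.-A. Ying, \emph{Nonlinear stability of strong
detonations for a viscous combustion model}, SIAM J. Math. Anal. \textbf{26}
(1995), 519--528.

\bibitem{LiuYu} T.-P. Liu and S.-H. Yu, \emph{Nonlinear stability of weak
detonation waves for a combustion model}, Comm. Math. Phys. \textbf{204} (1999),
551--586.

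\bibitem{LRTZ} G. Lyng, M. Raoofi, B. Texier and K. Zumbrun, \emph{Pointwise
Green function bounds and stability of combustion waves}, J. Differential
Equations \textbf{233} (2007), 654--698.

\bibitem{MZ} C. Mascia and K. Zumbrun, \emph{Stability of large-amplitude
viscous shock profiles of hyperbolic-parabolic systems}, Arch. Ration. Mech.
Anal. \textbf{172} (2004), 93--131.

\bibitem{MM} A. Matsumura and M. Mei, \emph{Nonlinear stability of viscous shock
profile for a non-convex system of viscoelasticity}, Osaka J. Math. \textbf{34}
(1997), 589--603.

\bibitem{MN} A. Matsumura and K. Nishihara, \emph{Asymptotic stability of
traveling waves for scalar viscous conservation laws with non-convex
nonlinearity}, Comm. Math. Phys. \textbf{165} (1994), 83--96.

\bibitem{MST} J. Metcalfe, J. Sterbenz and D. Tataru, \emph{Local energy decay
for scalar fields on time dependent non-trapping backgrounds}, Amer. J. Math.
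\textbf{142} (2020), 821--883.

\bibitem{Szepessy} A. Szepessy, \emph{Dynamics and stability of a weak
detonation wave}, Comm. Math. Phys. \textbf{202} (1999), 547--569.

\bibitem{TanTesei} D. Tan and A. Tesei, \emph{Nonlinear stability of strong
detonation waves in gas dynamical combustion}, Nonlinearity \textbf{10} (1997),
355--376.

\bibitem{Taylor} G. I. Taylor, \emph{The dynamics of the combustion products
behind plane and spherical detonation fronts in explosives}, Proc. Roy. Soc.
London Ser. A \textbf{200} (1950), 235--247.

\bibitem{TZ} B. Texier and K. Zumbrun, \emph{Transition to longitudinal
instability of detonation waves is generically associated with Hopf bifurcation
to time-periodic galloping solutions}, Comm. Math. Phys. \textbf{302} (2011),
1--51.

\bibitem{Wagner} D. H. Wagner, \emph{The existence and behavior of viscous
structure for plane detonation waves}, SIAM J. Math. Anal. \textbf{20} (1989),
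1035--1054.

\bibitem{ZZ} L. Zhang and H. Zhao, \emph{Stability of viscous shock waves of the
compressible Navier--Stokes system with large initial perturbations},
arXiv:2611.29329.

\end{thebibliography}

\end{document}
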